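\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\ii}{\mathbf i}
\newcommand{\ee}{\mathbf e}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title{NON-EXISTENCE OF SMALL SUPERCRITICAL\\ HYDROELASTIC SOLITARY WAVES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For water of finite depth under an elastic sheet, the Korteweg--de Vries approximation predicts a solitary wave at every Froude number slightly above one. Computations for the full Euler equations indicate that these waves always carry ripples at infinity. We prove that for every value of the flexural rigidity there is no small solitary wave with Froude number equal to or slightly above one.

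We first use a conservation law to show that such a wave would have a single crest. Next we continue a hypothetical sequence of waves to imaginary decay rates, and deduce that the $1:n$ resonance coefficients of periodic waves vanish for all large $n$. This forces certain exponentials to be algebraic, and the theorems of Gelfond--Schneider and Northcott lead to a contradiction.
\end{abstract}

\tableofcontents

\section{Introduction}

A hydroelastic wave is a wave on a perfect fluid covered by a thin elastic sheet, such as floating ice. We consider steady, two-dimensional, irrotational flow over a flat bed, under the massless Cosserat sheet of Toland and Plotnikov \cite{Tol08,PT11}. Once the depth, the density and the gravitational acceleration are normalized to $1$, two parameters remain: the Froude number $c$ and the flexural rigidity $D>0$. Linear waves of wavenumber $k$ satisfy
\[
c^2=(1+Dk^4)\frac{\tanh k}{k}.
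\]
Below the minimum of this speed, solitary waves have been constructed, for a range of $D$, by Groves, Hewer and Wahl\'en \cite{GHW16} and by Ahmad and Groves \cite{AG24}.

For $c$ slightly above $1$ there is a formal solitary wave, whose leading term is the KdV soliton. It travels at the same speed as a short linear wave, and one expects it to shed an exponentially small ripple. The question is whether the ripple can vanish. Vanden-Broeck and P\u{a}r\u{a}u \cite{VP11} studied these waves numerically for a simplified sheet, and Gao and Vanden-Broeck \cite{GV14} did so for the Cosserat sheet. The computations point to a negative answer, but to our knowledge this has not been proved for any value of $D$. We settle the question at small amplitude.

\begin{thm}[= Theorem \ref{thm-main}]\label{thm-intro}
For every $D>0$, there are no small hydroelastic solitary waves with $c\geq1$ sufficiently close to $1$.
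\end{thm}

We assume neither symmetry, nor a bound on the number of crests, nor a rate of decay.

The closest earlier results concern water with weak surface tension, where the same resonance occurs. Beale \cite{Bea91} constructed waves with ripples, and Sun \cite{Sun99} excluded true solitary waves of KdV type for Bond numbers close to $1/3$. For the fifth-order KdV model see Amick and McLeod \cite{AM91}. Lombardi \cite{Lom00} proved non-persistence of the homoclinic orbit for generic reversible systems with this resonance. These non-existence results rest on the non-vanishing of the leading coefficient of the ripple, a Stokes constant. That constant depends on all orders of the nonlinearity, and a genericity theorem leaves open what happens at a given value of the parameter.

Our proof does not evaluate the Stokes constant, and it applies even if the constant is zero. Let $\mu$ be the decay rate of the soliton. We build a holomorphic function $b(\mu)$, on a sector of opening greater than $\pi$, which vanishes along a given sequence of small solitary waves. It has a Gevrey asymptotic expansion at $0$, so it must vanish identically. For imaginary $\mu$ the soliton becomes a periodic function. The identity $b=0$ then says that the Stokes expansion of a periodic wave passes through the $1:n$ (Wilton) resonance without obstruction, for every large $n$. This is Theorem \ref{thm-criterion}.

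The gain is that the obstruction at a Wilton resonance is a finite expression. After $c$ and $D$ are eliminated, it is a nonzero rational function of $\tanh k$ with algebraic coefficients. Hence the resonant wavenumbers $k_n$ would have both $e^{2k_n}$ and $Dk_n^4$ algebraic, and we show that this cannot hold for all large $n$. The argument is by contradiction and gives no lower bound for the size of the ripples.

Several ingredients have antecedents. The use of an energy sign to exclude multiple crests goes back to Mielke, Holmes and O'Reilly \cite{MHO92}. Removing the factor $1/\sinh$ from the Fourier transform, so as to reach a Volterra equation, is the formal method of Akylas and Yang \cite{AY95}; see also \cite{PRG88}. The shallow water limit of our resonance coefficient is that of the Kawahara equation, whose non-vanishing is due to Creedon \cite{Cre24}.

Section \ref{sec:prelim} sets up the equations and a deformed convolution product. Section \ref{sec:crest} determines the shape of a small solitary wave, and Section \ref{sec:bounds} bounds its Fourier transform in a complex strip. Theorem \ref{thm-criterion} is proved in Section \ref{sec:criterion}. The arithmetic argument occupies Section \ref{sec:proof}.

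\section{Preliminaries}\label{sec:prelim}

The number $D>0$ is fixed throughout, and constants may depend on it. We write $\hat u(k)=\int u(\xi)e^{-\ii k\xi}d\xi$, and identify a Fourier multiplier with its symbol.

\subsection{The equation and its dispersion relation}

Let $z$ map the strip $\bR+\ii(0,1)$ conformally onto the fluid, with $z$ real on the bed and $\Im z(\xi+\ii)=1+\eta(\xi)$. Then
\[
z'(\xi+\ii)=1+a+\ii\eta',\qquad a=\cG\eta,\qquad \cG=k\coth k.
\]
Put $J=(1+a)^2+\eta'^2$. The arclength derivative is $\partial_s=J^{-1/2}\partial_\xi$, and the curvature is $\kappa=J^{-3/2}((1+a)\eta''-\eta'a')$. The steady Euler equations reduce to the Bernoulli condition
\begin{equation}\label{eq-wave}
\frac{c^2}{2}\Big(\frac1J-1\Big)+\eta+DP=0,\qquad P=\kappa_{ss}+\frac12\kappa^3 .
\end{equation}
We only deal with small $\eta$, for which $z'$ is uniformly close to $1$.

\begin{definition}
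A solitary wave is a nonzero real solution $\eta\in C^7(\bR)$ of \eqref{eq-wave} which tends to $0$ at $\pm\infty$ together with its first seven derivatives.
\end{definition}

We parametrize the speed, and define the dispersion function, by
\[
c^2=(1+D\mu^4)\frac{\tan\mu}{\mu}=1+\frac{\mu^2}3+\cdots,\qquad
\Delta_\mu(k)=c^2k\coth k-1-Dk^4 .
\]
The function $(k\coth k-1)/k^2=\sum_{n\geq1}2/(k^2+\pi^2n^2)$ decreases from $1/3$ on $k\ge0$. So the real zeros of $\Delta_0$ are a double zero at $0$ and two simple zeros $\pm k_0$, with $k_0>0$ and $\Delta_0'(k_0)<0$. Fix $d\in(0,1/8)$ so small that $\Delta_0$ has no other zero in
\[
\Sigma=\{k\in\bC:|\Im k|\leq4d(1+|\Re k|)\}.
\]
For small $\mu\in\bC$, the zeros of $\Delta_\mu$ in $\Sigma$ are $\pm\ii\mu$ and $\pm k_\mu$. Here $k_\mu$ is holomorphic in $\mu^2$, and is real when $\mu^2$ is real. Near $k=\mu=0$ we have $\Delta_\mu(k)=(k^2+\mu^2)(\frac13+o(1))$.

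\subsection{A quadratic system}

Let $p=J^{-1/2}-1$ and $v^0=(\eta,\eta',\dots,\eta'''',a,a',a'',a''',p)$. We have
\[
(1+p)^2((1+a)^2+\eta'^2)=1,\qquad p'=-(1+p)^3((1+a)a'+\eta'\eta'').
\]
Hence $P=\eta''''+Q_1(v^0)$ and $p=-a+Q_2(v^0)$, where $Q_1,Q_2$ are polynomials without constant or linear terms. Equation \eqref{eq-wave} becomes
\begin{equation}\label{eq-N}
\Delta_\mu\eta=N,\qquad N=c^2\Big(Q_2+\frac{p^2}2\Big)+DQ_1=c^2\Big(\frac{J^{-1}-1}2+a\Big)+D(P-\eta'''').
\end{equation}

Enlarge $v^0$ to a vector $v\in\bC^m$ by adjoining all monomials in $v^0$ of degrees $2$ to $\max\deg Q_i$. Then \eqref{eq-N}, the relation for $p$, and the definitions of $\eta^{(i)}$ and $a^{(i)}$ are linear in $v$. Each adjoined monomial is a product of two entries of lower degree. We obtain a system
\begin{equation}\label{eq-system}
A_\mu v=B(v,v),
\end{equation}
where $B$ is a constant symmetric bilinear map and the matrix $A_\mu(k)$ is holomorphic on $\Sigma$. The $\eta$-entry of a vector $w$ is denoted by $w_\eta$.

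The entries of $K_\mu=A_\mu^{-1}$ are linear combinations of $1$, of $k^i/\Delta_\mu$ with $i\le4$, and of $k^{i+1}\coth k/\Delta_\mu$ with $i\leq3$. Therefore
\begin{equation}\label{eq-K1}
|K_\mu(k)|\leq C\big(1+|k^2+\mu^2|^{-1}+|k^2-k_\mu^2|^{-1}\big),\qquad k\in\Sigma.
\end{equation}
Let $\ee$ be the vector with $\eta=a=1$, $p=-1$, and all other entries $0$. For constant $\eta$ we have $N=\frac32c^2\eta^2+O(\eta^3)$. Thus there is a linear form $\ell$ such that
\begin{equation}\label{eq-K2}
\lim_{(k,\mu)\to0}(k^2+\mu^2)K_\mu(k)f=3\ell(f)\ee,\qquad \ell(B(\ee,\ee))=\frac32 .
\end{equation}

\subsection{A deformed convolution product}

Let $S_h=\{|\Im k|\leq h\}$. Functions on $S_h$ will be continuous, holomorphic in the interior, and zero at $k=0$. For $Rh\geq1$ put
\[
\|\varphi\|_{R,h}=\sup_{S_h}\frac{|\varphi|}{W_R},\qquad W_R(k)=\frac{e^{R|k|}}{R(1+R|k|)^2}.
\]
For $\Re\mu>0$ define $\varphi\circledast_\mu\psi=\varphi*\psi+\cT_\mu(\varphi,\psi)$, where
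\begin{gather*}
(\varphi*\psi)(k)=\int_0^k\varphi(s)\psi(k-s)\,ds,\qquad
\cT_\mu(\varphi,\psi)(k)=\int_0^\infty\frac{\Gamma(k,s)}{e^{2\pi s/\mu}-1}\,ds,\\
\Gamma(k,s)=\varphi(s)\psi(k-s)-\varphi(-s)\psi(k+s)+\psi(s)\varphi(k-s)-\psi(-s)\varphi(k+s).
\end{gather*}
We set $\circledast_0=*$. For vector valued functions, $B(\varphi\circledast_\mu\psi)$ means $B$ with each product replaced by $\circledast_\mu$.

\begin{lemma}\label{lem-product}
Let $\|\varphi\|_{R,h},\|\psi\|_{R,h}\leq1$.
\begin{enumerate}
\item We have $\|\varphi*\psi\|_{R,h}\leq CR^{-2}$. The same bound holds for $\cT_\mu(\varphi,\psi)$ if $0<\mu\leq\pi/R$.
\item If $|\arg\mu|\leq\frac\pi2-\alpha$ and $R|\mu|$ is small in terms of $\alpha>0$, then $\cT_\mu$ is holomorphic in $\mu$ and $\|\cT_\mu(\varphi,\psi)\|_{R,h}\leq C_\alpha|\mu|^2$.
\item If $\mu>0$, $R=\pi/\mu$ and $h\geq\mu$, then $\varphi\circledast_\mu\psi$ extends to $S_{h+\mu/8}$, with norm at most $CR^{-2}$ there.
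\item In the situation of 2, if $l\geq1$ is an integer and $\ii l\mu\in S_h$, then
\[
(\varphi\circledast_\mu\psi)(\ii l\mu)=\ii\mu\sum_{i=1}^{l-1}\varphi(\ii i\mu)\,\psi(\ii(l-i)\mu).
\]
\end{enumerate}
Moreover, for $\mu>0$ the transform $u\mapsto\pi^{-1}\sinh(\pi k/\mu)\hat u(k)$ takes products of exponentially decaying functions to $\circledast_\mu$-products.
\end{lemma}

\begin{proof}
The bound for $*$ follows by integrating along the segment $[0,k]$. We have $W_R(k+s)\leq e^{R|s|}W_R(k)$, and Schwarz's lemma gives $|\varphi(s)|\leq C\min(1,R|s|)W_R(s)$ for real $s$. Thus
\[
\|\cT_\mu(\varphi,\psi)\|_{R,h}\leq\frac CR\int_0^\infty\frac{\min(1,Rs)\,e^{2Rs}}{(1+Rs)^2\,|e^{2\pi s/\mu}-1|}\,ds .
\]
This proves 1 and 2.

Put $\chi(s)=\frac12(\coth(\pi s/\mu)-\operatorname{sgn}\Re s)$. Then $\cT_\mu$ is the integral of $(\varphi(s)\psi(k-s)+\psi(s)\varphi(k-s))\chi(s)$ over $\bR$. For 3, let $\tau=\mu/8$ and shift both half lines upwards by $\tau$. The jump of $\chi$ cancels the two ends of the integral defining $*$, and we get
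\[
(\varphi\circledast_\mu\psi)(k)=\int_{\ii\tau}^{k-\ii\tau}\varphi(s)\psi(k-s)\,ds+\int_{\bR+\ii\tau}\big(\varphi(s)\psi(k-s)+\psi(s)\varphi(k-s)\big)\chi(s)\,ds .
\]
The right side is defined for $0\leq\Im k\leq h+\tau$. Since $R\tau=\pi/8$, it is bounded as before. The lower half plane is treated in the same way.

Statement 4 is the Abel--Plana formula. To obtain it, cut the strip $0\le\Im s\le\Im k$ along a path from $0$ to $k=\ii l\mu$, and apply the residue theorem to $\frac12\varphi(s)\psi(k-s)(\coth(\pi s/\mu)\mp1)$ on the right and left pieces.

The last assertion follows from the convolution theorem and the identity $\sinh(x+y)=\sinh x\sinh y\,(\coth x+\coth y)$.
\end{proof}

\section{The shape of a small solitary wave}\label{sec:crest}

Until the end of Section \ref{sec:criterion} we work under the following hypothesis.
\begin{itemize}
\item[(H)] There are solitary waves $\eta_j$, with parameters $\mu_j\geq0$, such that $\mu_j\to0$ and $\|\eta_j\|_{C^7}\to0$.
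\end{itemize}
We often omit the index $j$. Constants do not depend on $j$, and $o(1)$ refers to $j\to\infty$, uniformly in $\xi$. Our aim in this section is the following description.

\begin{prop}\label{prop-shape}
For large $j$ we have $\mu>0$. After a translation, $\int\xi\eta\,d\xi=0$,
\[
|\partial_\xi^iv|\leq C\mu^{2+i}e^{-2\mu|\xi|/3}\qquad(i=0,1,2),
\]
and $\mu^{-2}v(X/\mu)\to\frac13\operatorname{sech}^2(X/2)\,\ee$ locally uniformly.
\end{prop}

\begin{proof}
\emph{Step 1: four coordinates control the wave.} Write
\[
\frac1{\Delta_\mu}=\frac{\alpha_0}{k^2+\mu^2}+\frac{\alpha_1}{k_\mu^2-k^2}+K^\flat .
\]
Here $\alpha_0\to3$, the number $\alpha_1$ has a positive limit, and $K^\flat$ is even, holomorphic on $\Sigma$ and $O(k^{-2})$ at infinity. Put
\[
q=\frac{\alpha_0\Delta_\mu}{k^2+\mu^2}\,\eta,\qquad r=\frac{\alpha_1\Delta_\mu}{k_\mu^2-k^2}\,\eta,\qquad Z=(q,q',r,r').
\]
Then $Z=o(1)$, $Z$ tends to $0$ at infinity, and
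\begin{equation}\label{eq-qr}
q''=\mu^2q-\alpha_0N,\qquad r''=-k_\mu^2r+\alpha_1N,\qquad\eta=q+r+K^\flat N .
\end{equation}
Subtracting the polar parts from the other entries of $K_\mu$ in the same way, we find
\begin{equation}\label{eq-vZ}
v=\Lambda Z+\cM B(v,v).
\end{equation}
Here $\Lambda$ is a bounded constant matrix with first column $\ee+O(\mu^2)$, and the symbol $\cM$ is bounded and holomorphic on $\Sigma$.

Let $|f|_\xi$ be the norm of $f$ in $H^1(\xi-1,\xi+1)$. A symbol such as $\cM$ is bounded on $H^1$ with the weights $e^{\pm3d\xi}$. Hence
\begin{equation}\label{eq-local}
|\cM f|_\xi\leq C\sum_{y\in\xi+\mathbb Z}e^{-3d|y-\xi|}|f|_y .
\end{equation}
Set $\sigma=d/2$ and
\begin{gather*}
|Z|^2=\tfrac14\sigma^2q^2+q'^2+k_\mu^2r^2+r'^2,\\
[f](\xi)=\sup_ye^{-\sigma|y-\xi|}|f|_y,\qquad Z^*(\xi)=\sup_ye^{-\sigma|y-\xi|}|Z(y)| .
\end{gather*}
By \eqref{eq-qr}--\eqref{eq-local}, $[v]\leq CZ^*+o(1)[v]$. So $[v]\leq CZ^*$, and in particular $Z^*>0$. By \eqref{eq-qr}, the derivative of $|Z|$ is at most $\frac\sigma2|Z|+o(1)Z^*$ in absolute value.

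Suppose the supremum defining $Z^*(\xi)$ is attained at $y$. Then $Z^*(y)=|Z(y)|$, so $|(\log|Z|)'(y)|<\sigma$, and this forces $y=\xi$. We conclude that $Z$ never vanishes and that
\begin{equation}\label{eq-slow}
|v|_y\leq Ce^{\sigma|y-\xi|}|Z(\xi)|,\qquad|v'|_y\leq Ce^{\sigma|y-\xi|}|Z'(\xi)| .
\end{equation}
The second bound comes from the same argument applied to the differentiated equations.

Define $\rho\ge0$ by $\rho^2=r'^2+(k_\mu r-\alpha_1N/k_\mu)^2$. Then $|Z|$ is comparable to $|q|+|q'|+\rho$, and
\begin{equation}\label{eq-rho}
|\rho'|\leq C|N'|\leq C|Z||Z'|,\qquad|Z'|\leq C(|q'|+\rho+\mu^2|q|+|Z|^2).
\end{equation}
Together with \eqref{eq-vZ} and \eqref{eq-slow}, this gives
\begin{equation}\label{eq-vq}
|v-q(\xi)\ee|_y\leq Ce^{\sigma|y-\xi|}\big(|q'|+\rho+o(1)|Z|\big)(\xi).
\end{equation}
In particular
\begin{equation}\label{eq-Nq}
N=\tfrac32q^2+O\big(|Z|(|q'|+\rho)\big)+o(|Z|^2).
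\end{equation}

\emph{Step 2: a conservation law.} Let $\zeta=z'-1$, and let $\theta$ be the slope angle of the surface. If $F$ is bounded and holomorphic in the strip and real on the bed, then $\Im F=(\cG^{-1}\Re F)'$ on the surface. We also have
\[
(J^{-1}-1+2a)\eta'=\Im\frac{\zeta^3}{1+\zeta},\qquad
P\eta'=\big(\kappa_s\sin\theta-\tfrac12\kappa^2\cos\theta\big)'.
\]
Hence $N\eta'=H'$, where
\[
H=\frac{c^2}2\,\cG^{-1}\Re\frac{\zeta^3}{1+\zeta}+D\Big(\kappa_s\sin\theta-\frac{\kappa^2}2\cos\theta-\eta'''\eta'+\frac{\eta''^2}2\Big).
\]
The last bracket is a polynomial in $v^0$ of order at least three, and each of its terms contains a differentiated entry. So \eqref{eq-local} and \eqref{eq-vq} yield
\[
H=\tfrac12q^3+O\big(|Z|^2(|q'|+\rho)\big)+o(|Z|^3).
\]
The kernel $\mathfrak K$ of $K^\flat$ is even, and $e^{3d|y|}\mathfrak K'\in L^2$. Therefore $N(K^\flat N)'=H_1'$, where
\[
H_1(\xi)=-\int_0^\infty\mathfrak K'(y)\int_{\xi-y}^\xi N(t)N(t+y)\,dt\,dy=O(|Z|^4).
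\]
Now integrate $Nq'+Nr'=(H-H_1)'$ from infinity, using \eqref{eq-qr}:
\[
q'^2=\mu^2q^2+\frac{\alpha_0}{\alpha_1}(r'^2+k_\mu^2r^2)-2\alpha_0(H-H_1).
\]
Note that $q^2(|q'|+\rho)\leq|q|^{1/2}(|q|^3+q'^2+\rho^2)$. With $\alpha_2=\lim\alpha_0/\alpha_1>0$, we arrive at
\begin{equation}\label{eq-energy}
q'^2=\mu^2q^2-3q^3+\alpha_2\rho^2+o(|q|^3+q'^2+\rho^2).
\end{equation}

\emph{Step 3: $\mu$ is positive.} Suppose $\mu=0$. Then $\rho^2\leq C(q'^2+|q|^3)$, so $N\geq-Cq'^2$ by \eqref{eq-Nq}. Thus $q''\leq C'q'^2$. The bounded function $e^{-C'q}$ is then convex, hence constant. This gives $q=\rho=0$, contrary to $Z\neq0$.

\emph{Step 4: the tails.} Where $q\leq\mu^2/6$, we have $\mu^2q^2-3q^3\geq\max(\frac12\mu^2q^2,3|q|^3)$. On this set \eqref{eq-energy} becomes
\begin{equation}\label{eq-tail}
q'^2=(1+o(1))(\mu^2q^2-3q^3+\alpha_2\rho^2).
\end{equation}
In particular $q'\neq0$, $|q'|\geq\frac23\mu|q|$ and $|Z'|\leq C|q'|$ there. It follows that $q>0$ everywhere, and that the set consists of two half lines on which $q$ is monotone.

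On these half lines, \eqref{eq-rho} gives $|d\rho/dq|\leq C|Z|$. Integrating from infinity gives $\rho=o(q)$, and then $|Z|\leq Cq$ by \eqref{eq-tail}. Integrating again gives $\rho\leq Cq^2$. Hence $|Z'|\leq C\mu q$.

\emph{Step 5: the crest.} Start at the end of the left half line, and put $Q(X)=\mu^{-2}q(X/\mu)$. At that point $Q=\frac16$, $Q_X=(Q^2-3Q^3)^{1/2}+o(1)$ and $\rho=O(\mu^4)$. As long as $Q$, $Q_X$ and $\rho/\mu^3$ stay bounded, \eqref{eq-qr}, \eqref{eq-rho} and \eqref{eq-Nq} give
\[
Q_{XX}=Q-\tfrac92Q^2+o(1),\qquad\rho_X=O(\mu^4).
\]
By continuous dependence, a translate of $Q$ converges locally in $C^1$ to $\frac13\operatorname{sech}^2(X/2)$, and $\rho=O(\mu^4)$ on bounded $X$-intervals. So the right half line is reached after a bounded $X$-distance. Combining this with Step 4, we have on all of $\bR$
\[
q\leq C\mu^2e^{-2\mu|\xi|/3},\qquad|Z|\leq Cq,\qquad|Z'|\leq C\mu q,\qquad\rho\leq C\mu^2q .
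\]
Then $|Z''|\leq C\mu^2q$ by \eqref{eq-qr}. The bounds for $v$ and $v'$ follow from \eqref{eq-slow}. Differentiating \eqref{eq-vZ} twice gives $[v'']\leq C\mu^2q+o(1)[v'']$, which is the bound for $v''$. The convergence of $v$ follows from \eqref{eq-vq}. A further translation by $o(1/\mu)$ makes $\int\xi\eta\,d\xi=0$.
\end{proof}

\section{Uniform bounds in a complex strip}\label{sec:bounds}

Define $\varphi_j(k)=\pi^{-1}\sinh(\pi k/\mu_j)\,\hat v_j(k)$. By Lemma \ref{lem-product},
\begin{equation}\label{eq-phi}
A_\mu\varphi=B(\varphi\circledast_\mu\varphi).
\end{equation}
The Fourier transform of $\operatorname{sech}^2(X/2)$ is $4\pi\lambda/\sinh\pi\lambda$. So Proposition \ref{prop-shape} gives
\begin{equation}\label{eq-outer}
\mu^{-1}\varphi(\mu\lambda)\to\tfrac43\lambda\ee\ \text{ locally uniformly on }\bR,\qquad\varphi'(0)\to\tfrac43\ee,\qquad\varphi_\eta''(0)=0.
\end{equation}
This describes $\varphi$ for $k$ of size $\mu$. The next proposition controls it for $k$ of size $1$.

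\begin{prop}\label{prop-bound}
There is $R_*$ such that, for large $j$, $\varphi_j$ extends to $S_{3d}$ and $\|\varphi_j\|_{R_*,3d}\leq C$.
\end{prop}

We first widen the strip and then lower $R$. Call $(R,h)$ \emph{admissible} if either
\[
R=\pi/\mu,\quad\tfrac54\mu\leq h\leq3d,\qquad\text{or}\qquad1/d\leq R\leq\pi/\mu,\quad h=3d .
\]

Let $f=B(\varphi\circledast_\mu\varphi)$, so that $\varphi=K_\mu f$. As $f$ is the transform of $B(v,v)$, Proposition \ref{prop-shape} shows that $\|f\|_{\pi/\mu,5\mu/4}\leq C\mu^2$ and $f(\pm\ii\mu)=0$. Also $\varphi$ is holomorphic near the real axis. Hence $K_\mu f$ has no poles at $\pm\ii\mu$ or $\pm k_\mu$.

To estimate $K_\mu f$ we use the maximum principle in the discs of radius $\mu/4$ about $\pm\ii\mu$ and of radius $1/R$ about $\pm k_\mu$, and \eqref{eq-K1} elsewhere. The weight varies by a bounded factor on each disc. For $R=\pi/\mu$ we get $\|\varphi\|_{R,h}\leq CR^2\|f\|_{R,h}$. With Lemma \ref{lem-product}, this gives for admissible $h$
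\begin{equation}\label{eq-widen}
\|\varphi\|_{\pi/\mu,5\mu/4}\leq C,\qquad\|\varphi\|_{\pi/\mu,h+\mu/8}\leq C\|\varphi\|^2_{\pi/\mu,h}.
\end{equation}
For every admissible pair and every $L\geq7$ we get
\begin{equation}\label{eq-high}
\sup_{k\in S_h,\ |k|\geq L/R}\frac{|\varphi|}{W_R}\leq C_0(L^{-2}+R^{-1})\Big(\sup_{S_h}\frac{|\varphi|}{W_R}\Big)^2 .
\end{equation}
Put $C_1=1+\frac43|\ee|\sup_{x\geq0}x(1+x)^2e^{-x}$.

\begin{lemma}\label{lem-improve}
For every $C_2$ there are $R_0$ and $j_0$ with the following property. If $j\geq j_0$, $(R,h)$ is admissible, $R\geq R_0$ and $\|\varphi_j\|_{R,h}\leq C_2$, then $\|\varphi_j\|_{R,h}\leq C_1$.
\end{lemma}

\begin{proof}
Suppose this fails along a sequence with $j\to\infty$ and $R\to\infty$. Put $\Phi_j(\lambda)=R\varphi_j(\lambda/R)$. These functions are locally bounded on $S_{Rh}$. When $R=\pi/\mu$, they are locally bounded on $S_{Rh+\pi/8}$ by \eqref{eq-widen}. Pass to a subsequence along which $R\mu$ converges, $Rh$ has a limit in $(0,\infty]$, and $\Phi_j$ converges locally uniformly to some $\Phi$.

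By \eqref{eq-high}, the bound $C_1$ can only fail in a fixed disc $|\lambda|\leq L$. So it suffices to show that $\Phi=\frac43\lambda\ee$. If $\lim R\mu>0$, this follows from \eqref{eq-outer}.

If $R\mu\to0$, then $h=3d$ and $\Phi$ is entire. We have
\[
\Phi_j=R^{-2}K_\mu(\lambda/R)B(\Phi_j\circledast_{R\mu}\Phi_j).
\]
By \eqref{eq-K2} and Lemma \ref{lem-product}, the limit satisfies
\[
\Phi=\Phi_\eta\ee,\qquad\lambda^2\Phi_\eta=\tfrac92\,\Phi_\eta*\Phi_\eta .
\]
By \eqref{eq-outer}, $\Phi_\eta=\frac43\lambda+O(\lambda^3)$. If the next nonzero term had degree $n$, comparing coefficients would give $(n+1)(n+2)=12$. This is impossible for $n\geq3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-bound}]
Applying \eqref{eq-widen} and Lemma \ref{lem-improve} alternately, we obtain $\|\varphi\|_{\pi/\mu,3d}\leq C_1$.

Choose $L\geq7$ and $R_0\geq2/d$ so that $2C_0C_1(L^{-2}+R_0^{-1})<1$, and so that Lemma \ref{lem-improve} holds with $C_2=2C_1$. Suppose that $\|\varphi\|_{R,3d}\leq C_1$ for some $R\in[2R_0,\pi/\mu]$. For $k_*>0$ and $0\leq\gamma\leq R/(2L)$, consider the weight
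\[
W(k)=W_R(k)\,e^{-\gamma\min(|k|,k_*)} .
\]
The function $\min(x,k_*)$ is subadditive. Also $W\leq W_R$ and $W(k+s)\leq Ce^{R|s|}W(k)$. These are the only properties of the weight needed for \eqref{eq-high}. So we may assume that $C_0$ was chosen to make \eqref{eq-high} valid for all such $W$.

The quantity $\sup|\varphi|/W$ is finite, continuous in $\gamma$, and at most $C_1$ at $\gamma=0$. It cannot equal $2C_1$. Indeed, the region $|k|\leq L/R$ contributes at most $e^{1/2}C_1$, and by \eqref{eq-high} the rest would contribute less than $2C_1$.

Letting $k_*\to\infty$, we get $\|\varphi\|_{R',3d}\leq2C_1$ for $R'=R(1-\frac1{2L})$. Lemma \ref{lem-improve} restores the bound $C_1$. We repeat this until $R<2R_0$, and take $R_*=2R_0$.
\end{proof}

\section{A necessary condition for solitary waves}\label{sec:criterion}

For large $n$, the equation $nk=k_{-\ii k}$ has a unique small solution $k=k_n>0$, and $nk_n\to k_0$. From now on $k_n$ denotes this solution. For $\mu=-\ii k_n$ we have
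\begin{equation}\label{eq-resonance}
\Delta_\mu(k_n)=\Delta_\mu(nk_n)=0,\qquad\Delta_\mu(lk_n)\neq0\quad(1<l<n).
\end{equation}
This is the $1:n$ resonance. We now show that (H) makes it degenerate.

\begin{thm}\label{thm-criterion}
Assume (H). For every large $n$, and $\mu=-\ii k_n$, there are $w_1,\dots,w_n\in\bC^m$ with $(w_1)_\eta\neq0$ and
\begin{equation}\label{eq-Stokes}
A_\mu(lk_n)w_l=\sum_{i=1}^{l-1}B(w_i,w_{l-i}),\qquad1\leq l\leq n .
\end{equation}
\end{thm}

The content lies in the equation for $l=n$, whose matrix is singular.

\subsection{The linearized limit equation}

Let $\cX_{R,h}$ be the Banach space of $\bC^m$-valued functions on $S_h$ with $\varphi/W_R\to0$ at infinity. Let $\cX'_{R,h}$ be the subspace defined by $\varphi_\eta''(0)=0$.

Polynomials are dense in $\cX_{R,h}$. To see this, drop for a moment the condition $\varphi(0)=0$. The function $e^{yk}$ depends holomorphically on $y$ for $|\Re y|<R$, so it lies in the closure of the polynomials. By Fourier inversion, so does $\varphi((1-\epsilon)k)e^{-\epsilon k^2}$, and this tends to $\varphi$ as $\epsilon\to0$.

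By Proposition \ref{prop-bound} and Montel's theorem, we may assume that $\varphi_j\to\varphi_\infty$ in $\cX'_{R,2d}$ for every $R\geq2R_*$. By \eqref{eq-outer}, $\varphi_\infty=\frac43k\ee+O(k^2)$. Put
\[
\omega_\mu(k)=\frac{(k^2+\mu^2)(k^2-k_\mu^2)}{(k^2+1)^2},\qquad\widetilde K_\mu=\omega_\mu K_\mu .
\]
Both are bounded and holomorphic for $k\in\Sigma$ and small $\mu\in\bC$. Equation \eqref{eq-phi} is equivalent to $\omega_\mu\varphi=\widetilde K_\mu B(\varphi\circledast_\mu\varphi)$, and $\varphi_\infty$ solves it for $\mu=0$. The linearization at this solution is
\[
\cL\psi=\omega_0\psi-2\widetilde K_0B(\varphi_\infty*\psi).
\]

\begin{lemma}\label{lem-linear}
For large $R$ there are vector polynomials $\chi_1,\dots,\chi_{n_0}$ such that
\[
\cX'_{R',h}\oplus\bC^{n_0}\to\cX_{R',h},\qquad(\psi,b)\mapsto\cL\psi-\sum_ib_i\chi_i
\]
is an isomorphism for $R'\in\{R,2R\}$ and $d\leq h\leq2d$. The inverse is bounded uniformly in $h$.
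\end{lemma}

\begin{proof}
The norms $\|\varphi_\infty\|_{R,2d}$ stay bounded as $R\to\infty$. So the second term of $\cL$ has norm $O(R^{-2})$. Let $U$ be the union of the discs of radius $d/2$ about $0$ and $\pm k_0$. Outside $U$, $|\omega_0|$ is bounded below. For a fixed large $R$ it follows that
\begin{equation}\label{eq-Fredholm}
\|\psi\|_{R',h}\leq C\|\cL\psi\|_{R',h}+C\sup_U|\psi| .
\end{equation}
This remains true if the second term of $\cL$ is multiplied by a number in $[0,1]$. Restriction to $U$ is compact. Hence $\cL$ is Fredholm, with the same index as multiplication by $\omega_0$. That index does not depend on $R'$ or $h$.

Suppose $\cL\psi=0$, and let $\psi_nk^n$ be the first nonzero Taylor term of $\psi$. By \eqref{eq-K2},
\[
(n+1)(n+2)\psi_n=8\,\ell(B(\ee,\psi_n))\,\ee .
\]
So $\psi_n$ is a multiple of $\ee$ and $n=2$. This is excluded in $\cX'$. Thus $\cL$ is injective.

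Choose polynomials $\chi_i$ forming a basis of a complement to the range in $\cX_{R,2d}$. In each of the other spaces, the augmented operator has index zero and its range contains all the polynomials of that space. So it is an isomorphism. The uniform bound follows from \eqref{eq-Fredholm} and the bound for $h=d$.
\end{proof}

\subsection{Continuation to complex decay rates}

The product $\circledast_\mu$ is only defined for $\Re\mu>0$. To pass the imaginary axis, we rotate the variable $k$. For $t\in\bC$ near $1$ define
\[
F(\varphi,b;\nu,t)=\omega_{t\nu}(tk)\,\varphi-t\widetilde K_{t\nu}(tk)\,B(\varphi\circledast_\nu\varphi)-\sum_ib_i\chi_i(tk).
\]
We have $F(\varphi_\infty,0;0,1)=0$. By Lemmas \ref{lem-product} and \ref{lem-linear}, the implicit function theorem applies, with $\nu$ in any closed subsector of $\Re\nu>0$. The allowed neighborhood of $t=1$ does not depend on the subsector, because $\cT_\nu\to0$ in each of them.

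So we can fix a small $\alpha>0$ with the following property. For $|t-1|\leq3\alpha$, and for small $\nu$ in
\[
V=\{|\arg\nu|\leq\tfrac\pi2-\tfrac\alpha2\}\cup\{0\},
\]
the equation $F=0$ has a solution $(\varphi,b)(\nu,t)\in\cX'_{R,2d}\oplus\bC^{n_0}$, holomorphic in the interior of this set. It is the only solution in a fixed ball about $(\varphi_\infty,0)$, and $F$ is uniformly bi-Lipschitz on that ball. We may require the last two properties for the norms $\|\cdot\|_{R,d}$ and $\|\cdot\|_{2R,d}$ as well. Shrinking $\alpha$, we may also assume that $|\varphi_\eta'(0)|\geq1$.

For real $s$ near $1$, a change of variables gives
\[
F(\varphi(s\,\cdot),b;\nu/s,st)(k)=F(\varphi,b;\nu,t)(sk).
\]
The function $\varphi(s\,\cdot)$ is close to $\varphi$ in $\cX'_{2R,d}$. By uniqueness, $b(\nu/s,st)=b(\nu,t)$. As $b$ is holomorphic, $(t\partial_t-\nu\partial_\nu)b=0$. Consequently
\[
b(\mu):=b(\mu e^{-\ii\vartheta},e^{\ii\vartheta}),\qquad|\vartheta|\leq2\alpha,
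\]
does not depend on $\vartheta$. It is a bounded holomorphic function of small $\mu$ in the sector $|\arg\mu|\leq\frac\pi2+\alpha$. Since $(\varphi_j,0)$ solves $F=0$ at $(\mu_j,1)$, we have
\begin{equation}\label{eq-zeros}
b(\mu_j)=0\quad\text{for large }j.
\end{equation}

\begin{lemma}\label{lem-Gevrey}
Fix $t$ with $|t-1|\leq3\alpha$. There are vectors $b^{(n)}$ and a constant $C$ such that
\[
\Big|b(\nu,t)-\sum_{n<M}b^{(n)}\nu^n\Big|\leq(CM|\nu|)^M
\]
whenever $M\geq1$, $\nu\in V$ and $CM|\nu|\leq1$.
\end{lemma}

\begin{proof}
Put $\delta=d/M$. We use the norms $\|\cdot\|_{R,h}$ with $d\leq h\leq2d$, and call $h$ the width. Suppose $\varphi,\psi$ have norm at most $1$ at width $h$. For $0<\varrho\leq d$, $k\in S_{h-\varrho}$ and $s\geq0$, Cauchy's estimate gives
\[
|\partial_s^i\Gamma(k,s)|\leq C\,i!\,\varrho^{-i}e^{2Rs}W_R(k).
\]
We have $\Gamma(k,0)=0$. For $i\geq1$ and small $\nu\in V$,
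\[
\int_0^\infty\frac{s^i\,ds}{e^{2\pi s/\nu}-1}=i!\Big(\frac\nu{2\pi}\Big)^{i+1}\sum_{l\geq1}l^{-i-1},\qquad
\int_0^\infty\frac{s^ie^{2Rs}\,ds}{|e^{2\pi s/\nu}-1|}\leq i!\,(C|\nu|)^{i+1}.
\]
Expand $\Gamma$ in $s$ by Taylor's formula. This expands $\cT_\nu$ in powers of $\nu$. At order $n$ take $\varrho=n\delta$, and use $n!\leq n^n$. We find that the coefficient of $\nu^n$, and also the remainder of order $n$ divided by $\nu^n$, map width $h$ to width $h-n\delta$ with norm at most $(CM)^n$. The remaining dependence of $F$ on $\nu$ is holomorphic in a full disc. So the same statement holds for the linear and bilinear parts of $F$.

Write $u=(\varphi,b)$. There is a unique formal solution $\sum u_n\nu^n$ of $F=0$ with $u_0=u(0,t)$. Each $u_n$ is obtained from the earlier ones by inverting $\partial_uF(u_0;0,t)$. By Lemma \ref{lem-linear} and the smallness of $\alpha$, this inverse is bounded uniformly in the width.

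Measure $u_n$ at width $2d-n\delta$. A term which combines $u_i$, $u_{i'}$ and the coefficient of order $n-i-i'$ is then controlled at width $2d-n\delta$. Hence, up to order $M$, the series $\sum_{n\geq1}\|u_n\|\nu^n$ is majorized by the solution $y$, vanishing at $x=0$, of
\[
y=Cy^2+C(1+y)^2\frac x{1-x},\qquad x=CM\nu .
\]
This solution is analytic at $x=0$. So $\|u_n\|\leq(C'M)^n$ for $1\leq n\leq M$.

Substitute $\tilde u=\sum_{n<M}u_n\nu^n$ in $F$. In the term containing $u_i$ and $u_{i'}$ with $i+i'<M$, expand the operator to order $M-i-i'$, and treat the linear terms likewise. All powers of $\nu$ below $M$ cancel. For small $M|\nu|$, what remains has norm at most $(C''M|\nu|)^M$ at width $d$, and $\tilde u$ lies in the ball where $F$ is bi-Lipschitz. The estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-criterion}]
By \eqref{eq-zeros}, all the $b^{(n)}$ vanish for $t=1$. They also vanish for $t=e^{\pm2\ii\alpha}$, because the corresponding sectors in the $\mu$-plane contain the positive axis. Take $M=\lfloor1/(eC|\nu|)\rfloor$ in Lemma \ref{lem-Gevrey}. We obtain $|b(\mu)|\leq Ce^{-\epsilon/|\mu|}$ on $|\arg\mu|\leq\frac\pi2+\alpha$, for some $\epsilon>0$. By Watson's theorem \cite{Bal00}, a holomorphic function with such a bound on a sector of opening greater than $\pi$ is zero. So $b\equiv0$.

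Now take $\mu=-\ii k_n$, $t=e^{-2\ii\alpha}$ and $\nu=\mu/t\in V$. Since $b=0$, the function $\varphi=\varphi(\nu,t)$ satisfies
\[
A_\mu(tk)\varphi(k)=t\,B(\varphi\circledast_\nu\varphi)(k),\qquad k\in S_{2d}.
\]
We may assume that $2\alpha k_0<d$. Then, for large $n$, the points $\ii l\nu=lk_ne^{2\ii\alpha}$ with $1\le l\leq n$ lie in $S_d$. Put $w_l=k_n\varphi(\ii l\nu)$. Part 4 of Lemma \ref{lem-product} gives \eqref{eq-Stokes}. Finally $(w_1)_\eta\neq0$ for large $n$, because $|\varphi_\eta'(0)|\geq1$ and $\varphi$ is uniformly bounded near $0$.
\end{proof}

\section{Proof of the non-existence theorem}\label{sec:proof}

Here is the precise form of Theorem \ref{thm-intro}.

\begin{thm}\label{thm-main}
For every $D>0$ there is $\delta>0$ such that \eqref{eq-wave} has no solitary wave with $1\leq c<1+\delta$ and $\|\eta\|_{C^7}<\delta$.
\end{thm}

If this fails, then (H) holds. The theorem therefore follows from Theorem \ref{thm-criterion} and Propositions \ref{prop-algebraic} and \ref{prop-transcendental} below.

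\subsection{The resonance coefficient}

\begin{prop}\label{prop-algebraic}
If \eqref{eq-Stokes} has a solution with $(w_1)_\eta\neq0$, then $\tanh k_n$ is algebraic.
\end{prop}

\begin{proof}
Write $k=k_n$, $T=\tanh k$ and $\beta=Dk^4$. Put $g_l=lT\coth(lk)$. This is a rational function of $T$ with rational coefficients. From $\Delta_\mu(k)=0$ we get $c^2k=(1+\beta)T$, and hence
\[
\delta_l:=\Delta_\mu(lk)=(1+\beta)g_l-1-\beta l^4 .
\]
We have $1<g_n<n$, so $\delta_n=0$ gives
\begin{equation}\label{eq-beta}
\beta=\frac{g_n-1}{n^4-g_n},\qquad\text{equivalently}\qquad g_n=\frac{1+\beta n^4}{1+\beta}.
\end{equation}

Let $E=e^{\ii k\xi}$. Equation \eqref{eq-Stokes} says that $\sum w_lE^l$ solves \eqref{eq-system} modulo $E^{n+1}$. Its $\eta$-entry therefore solves \eqref{eq-N} to the same order. Write $k\eta=\sum Y_lE^l$. Then
\[
a=T^{-1}\sum g_lY_lE^l,\qquad\eta'=\ii\sum lY_lE^l .
\]
Each term of $P-\eta''''$ contains exactly three derivatives falling on $a$ and $\eta'$. So $P-\eta''''=k^3\Pi$, where $\Pi$ is a power series over $\bQ$, of order at least two, in $a$, $\eta'$ and their images under powers of $\ii E\partial_E$. Thus
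\begin{equation}\label{eq-rec}
\delta_lY_l=N_l\quad(l\leq n),\qquad\sum N_lE^l=(1+\beta)T\Big(\frac{J^{-1}-1}2+a\Big)+\beta\Pi .
\end{equation}
The coefficient $N_l$ involves only $Y_1,\dots,Y_{l-1}$. After rescaling $E$, we may assume that $Y_1=T^3$.

Now regard $T$ as an indeterminate, and define $\beta$ by \eqref{eq-beta}. As $T\to0$,
\[
g_l=1+\frac{l^2-1}3T^2+O(T^4),\qquad\beta=\frac{T^2}{3(n^2+1)}+O(T^4),
\]
and so
\[
\delta_l=\frac{(l^2-1)(n^2-l^2)}{3(n^2+1)}T^2+O(T^4).
\]
Hence \eqref{eq-rec} defines $Y_2,\dots,Y_{n-1}$ and $N_n$ as elements of $\bQ(\ii)(T)$.

We claim that $Y_l=y_lT^3+O(T^4)$ with $y_l>0$, for $l<n$. This holds for $l=1$. Assume it below order $l$. To that order $a=T^2\sum y_iE^i+O(T^3)$ and $\eta'=O(T^3)$. Since $\frac12(J^{-1}-1)+a=\frac32a^2-\frac12\eta'^2+\cdots$, we get
\[
N_l=\frac32T^5\sum_{i=1}^{l-1}y_iy_{l-i}+O(T^6).
\]
Dividing by $\delta_l$ proves the claim. The same formula for $l=n$ shows that the rational function $N_n$ is not zero.

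By \eqref{eq-resonance}, none of the denominators used above vanishes at $T=\tanh k_n$. At that point $N_n=\delta_nY_n=0$. So $\tanh k_n$ is algebraic.
\end{proof}

\subsection{Transcendence of the resonant wavenumbers}

We use two classical theorems.
\begin{itemize}
\item (Gelfond--Schneider; see \cite{Bak75}.) If $x,y>1$ are real algebraic numbers, then $\log x/\log y$ is rational or transcendental.
\item (Northcott; see \cite{BG06}.) A number field has only finitely many elements of bounded absolute logarithmic height.
\end{itemize}

\begin{prop}\label{prop-transcendental}
The number $\tanh k_n$ is transcendental for infinitely many $n$.
\end{prop}

\begin{proof}
Suppose that $x_n=e^{2k_n}$ is algebraic for all $n\geq n_1$. By \eqref{eq-beta}, which only uses \eqref{eq-resonance}, the number $\beta_n=Dk_n^4$ lies in $\bQ(x_n)$. So
\[
r_n:=\frac{\log x_n}{\log x_{n_1}}=\Big(\frac{\beta_n}{\beta_{n_1}}\Big)^{1/4}
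\]
is algebraic. By the Gelfond--Schneider theorem it is rational.

Let $\mathbb F=\bQ(x_{n_1})\subset\bR$. Then $\beta_n=r_n^4\beta_{n_1}\in\mathbb F$. In terms of $x=e^{2k}$, the function $g_n$ is
\[
G_n(x)=n\,\frac{(x-1)(x^n+1)}{(x+1)(x^n-1)} .
\]
By \eqref{eq-beta}, we have
\begin{equation}\label{eq-G}
G_n(x_n)\in\mathbb F,\qquad G_n(x_n)\to1+Dk_0^4 .
\end{equation}

The height of $x_n=x_{n_1}^{r_n}$ is $r_n$ times that of $x_{n_1}$, so it is bounded. Also $x_n>1$ and $x_n\to1$. By Northcott's theorem, $x_n\notin\mathbb F$ for all large $n$. Let $M\geq2$ be its degree over $\mathbb F$.

A power of $x_n$ lies in $\mathbb F$, so all conjugates of $x_n$ over $\mathbb F$ have modulus $x_n$. Their product is real, and so equals $\pm x_n^M$. Hence $x_n^M\in\mathbb F$, and the minimal polynomial of $x_n$ is $x^M-x_n^M$. In particular some conjugate $x_n'$ has $\Re x_n'\leq0$, and thus $|x_n'-1|\geq|x_n'+1|$. Since $G_n(x_n)\in\mathbb F$, we obtain
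\[
G_n(x_n)=|G_n(x_n')|\geq n\,\frac{x_n^n-1}{x_n^n+1}=n\tanh(nk_n).
\]
The right side tends to infinity, because $nk_n\to k_0>0$. This contradicts \eqref{eq-G}.
\end{proof}

\end{document}
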